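\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\im}{{\rm i}}
\newcommand{\Ups}{\Upsilon}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\LD}{L_{\rm Dir}}
\newcommand{\LN}{L_{\rm Neu}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{criterion}{Criterion}
\numberwithin{equation}{section}

\begin{document}

\title{Degenerate critical points and the sharp Gevrey index of the linearised Prandtl equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Prandtl equations linearised around a stationary shear flow whose critical points are allowed to be degenerate.

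Our first result removes the non-degeneracy assumption from the instability of G\'erard-Varet and Dormy. An extremum of any even order $n$ generates exact eigenmodes with growth rate proportional to $|k|^{2/(n+2)}$ at the tangential frequency $k$. The same happens for some strictly increasing flows, for instance when the wall is a critical point of order $n\geq 3$.

Secondly, we prove that nothing grows faster when $n$ is the least order of the critical points. If this order is attained at an extremum, the exact threshold between well-posedness and non-existence is therefore the Gevrey class $1+n/2$. In particular, there are non-monotone flows that are well posed beyond the class $2$.

The proofs reduce the eigenproblem to the square of an anharmonic oscillator.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
We address two questions about the linearised Prandtl system
\begin{equation}\label{eq:Prandtl}
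\begin{cases}
\partial_t u+U\partial_x u+vU'-\partial_y^2u=0,\qquad \partial_xu+\partial_yv=0,\quad &(t,x,y)\in(0,T)\times\mathbb T\times\R_+,\\
u_{|y=0}=v_{|y=0}=0,
\end{cases}
\end{equation}
around a shear flow $U=U(y)$ with degenerate critical points. The first is whether such points generate high-frequency instabilities (cf.\ Theorem~\ref{thm:eigen}). The second is how much regularity in $x$ is needed to solve \eqref{eq:Prandtl} in their presence (cf.\ Theorem~\ref{thm:upper} and Corollary~\ref{cor:Gevrey}).

A critical point $a\geq0$ of $U$ has \emph{order} $n\geq2$ if
\begin{equation}\label{eq:order}
U(y)=U(a)+b\,(y-a)^n+O(|y-a|^{n+1}),\qquad b\neq0.
\end{equation}
We call a real function $U\in C^\infty([0,\infty))$ \emph{admissible} if it has a finite, non-zero number of critical points, all of finite order, and if for some $C>0$
\begin{equation}\label{eq:tail}
|U''(y)|+|U'''(y)|\leq C|U'(y)|,\qquad |U'(y)|\leq Ce^{-y/C}\qquad\text{for } y\geq C.
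\end{equation}
The Fourier coefficients in $x$ of a solution satisfy $\partial_tu_k=A_ku_k$, where
\[
A_ku=u''-\im kUu+\im kU'\int_0^yu,\qquad D(A_k)=H^2\cap H^1_0(\R_+).
\]
By Hardy's inequality, $A_k-\partial_y^2$ is bounded on $L^2(\R_+)$ with norm at most $C_0|k|$. Thus $A_k$ generates an analytic semigroup, and $\|e^{tA_k}\|\leq e^{C_0|k|t}$.

The results are stated in Sections~\ref{sec:intro1} and~\ref{sec:intro2}. Section~\ref{sec:forms} rewrites the problem in terms of a Schr\"odinger operator. Sections~\ref{sec:model}, \ref{sec:upper} and~\ref{sec:eigen} prove the three theorems, and Section~\ref{sec:cor} contains the proof of the corollary and some examples. An estimate for Green's functions is deferred to Appendix~\ref{sec:app}.

\subsection{Unstable modes at degenerate critical points}\label{sec:intro1}

For strictly monotone flows, the Prandtl equations are well posed with finite regularity \cite{OS,AWXY,MW}. An instability with growth rate $\sqrt{|k|}$ at a critical point of order $2$ was found formally in \cite{CHT}, and G\'erard-Varet and Dormy \cite{GD} proved that it leads to ill-posedness in Sobolev spaces. Later work obtained non-existence of solutions for \eqref{eq:Prandtl}, nonlinear consequences, and more general behaviour at infinity \cite{GN,GuoN,LiuY}. Recently, De Anna and Kortum \cite{DK2} reached ill-posedness at the level of the Gevrey class $4$ for time-dependent shear flows. All these results require a non-degenerate critical point.

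They rest on a spectral condition for an ODE, which we formulate for a general local profile $V$. This is a smooth real function on $\R$ (interior points) or on $[0,\infty)$ (the wall).

\begin{criterion}\label{crit}
There exist $\lambda_0\in\CC$ with $\Re\lambda_0>0$, a constant $c\in\CC$ and a solution $\Ups\not\equiv0$ of
\begin{equation}\label{eq:ODE}
P\Ups'-P'\Ups-\Ups'''=0,\qquad P=\lambda_0+\im V,
\end{equation}
with the following properties for $l=0,1,2$.
\begin{itemize}
\item As $z\to+\infty$, $(\Ups-cP)^{(l)}/P\to0$.
\item On $\R$, $\Ups^{(l)}/P\to0$ as $z\to-\infty$. On $[0,\infty)$, $\Ups(0)=\Ups'(0)=0$.
\end{itemize}
\end{criterion}

\noindent
For $V=-z^2$, this corresponds to the condition of \cite{GD}. De Anna and Kortum \cite{DK1} solved that case explicitly and found $\lambda_0=e^{-\im\pi/4}$. They rotate the variable to make \eqref{eq:ODE} real, reduce it to the square of the harmonic oscillator, and sort the resulting hypergeometric solutions by their growth at infinity. We follow this idea throughout. For $V=z^n$ with $n\geq3$, the oscillator is anharmonic and $P$ no longer solves \eqref{eq:ODE}. The equation is nevertheless still hypergeometric at $\lambda_0=0$, and this is enough to detect an unstable mode.

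\begin{theorem}\label{thm:model}
The profile $V(z)=z^n$ satisfies Criterion~\ref{crit} on $\R$ for every even $n\geq2$, and on $[0,\infty)$ for every integer $n\geq3$. In both cases $\lambda_0=Ee^{\im\pi/(n+2)}$ for some $E>0$.
\end{theorem}

\noindent
These local modes give exact eigenvalues of $A_k$.

\begin{theorem}\label{thm:eigen}
Let $U$ be admissible and let $a$ be a critical point of order $n$, with $b$ as in \eqref{eq:order}.
\begin{enumerate}[(i)]
\item Assume that $a>0$ and $n$ is even, or that $a=0$ and $n\geq3$. Assume also that any other critical point $a'$ with $U(a')=U(a)$ has order larger than $n$, or has order $n$ and satisfies $a'<a$. Then, for all large $k$, the operator $A_k$ has an eigenvalue
\[
\mu_k=-\im kU(a)+(|b|k)^{\frac2{n+2}}\Big(Ee^{\pm\frac{\im\pi}{n+2}}+o(1)\Big),\qquad k\to+\infty,
\]
where $\pm={\rm sgn}(b)$ and $E>0$ is given by Theorem~\ref{thm:model}.
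\item There is an absolute constant $n_0\geq3$ with the following property. If $U$ is monotone, $a>0$ and $n\geq n_0$, then for all large $k$ the operator $A_k$ has an eigenvalue with $\Re\mu_k\geq\frac12(n^n|b|k)^{\frac2{n+2}}$.
\end{enumerate}
\end{theorem}

\subsection{The sharp Gevrey index}\label{sec:intro2}

For $s\geq1$ and $\tau>0$, let $G^s_\tau$ be the space of functions on $\mathbb T\times\R_+$ such that
\[
\sum_{k\in\mathbb Z}e^{2\tau|k|^{1/s}}\|u_k\|_{L^2(\R_+)}^2<\infty.
\]
Near non-degenerate critical points, well-posedness was obtained for $s=7/4$ in \cite{GM}, for $s<2$ at the linear level in \cite{CWZ}, and for $s=2$ in \cite{LY}. Dietert and G\'erard-Varet \cite{DG} then reached $s=2$ with no assumption on the critical points. To our knowledge, this is the best available result for \eqref{eq:Prandtl} around a degenerate extremum. The whole range between the Gevrey class $2$ and Sobolev spaces was thus undecided.

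Our next theorem shows that flatter critical points cost less regularity.

\begin{theorem}\label{thm:upper}
Let $U$ be admissible and let $n$ be the least order of its critical points. There is $C>0$ such that
\[
\|e^{tA_k}\|_{L^2\to L^2}\leq C(1+|k|)^4\exp\Big(Ct|k|^{\frac2{n+2}}\Big)\qquad\text{for all }t\geq0,\ k\in\mathbb Z.
\]
\end{theorem}

\noindent
By a \emph{solution} of \eqref{eq:Prandtl} with datum $u^{\rm in}$ we mean a function $u\in L^\infty(0,T;L^2)$ with $u_k(t)=e^{tA_k}u_k^{\rm in}$ for every $k$. Any weak solution in $L^\infty(0,T;L^2)$ with $\partial_yu\in L^2$ has this form, since each mode solves a bounded perturbation of the heat equation.

\begin{cor}\label{cor:Gevrey}
Let $U$ be admissible, let $n$ be the least order of its critical points, and set $s_*=1+n/2$.
\begin{enumerate}[(i)]
\item Let $1\leq s\leq s_*$ and $0<\tau'<\tau$. Every datum in $G^s_\tau$ generates a unique solution in $C([0,T];G^s_{\tau'})$, which depends continuously on the datum. Here $T$ is arbitrary if $s<s_*$, and $T=(\tau-\tau')/C$ if $s=s_*$, with $C$ depending only on $U$.
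\item Suppose that one of the following holds:
\begin{itemize}
\item the order $n$ is attained at a local extremum $a>0$;
\item $n\geq3$, and this order is attained only at the wall;
\item $U$ is monotone and $n\geq n_0$.
\end{itemize}
Then for every $s>s_*$ there is a real datum in $\bigcap_{\tau>0}G^s_\tau$ that has no solution on any interval $(0,T)$.
\item Suppose instead that $U$ attains its supremum or its infimum, and that this value differs from $U(0)$. Then such a datum exists for all sufficiently large $s$.
\end{enumerate}
\end{cor}

\noindent
Part (iii) applies to every admissible flow with an overshoot or a back flow, however degenerate its extrema are. The case $n=2$ is covered by the proofs, but our concern is $n\geq3$. The exponent $2/(n+2)$ is also that of enhanced dissipation near a critical point of order $n$ \cite{BCZ}. Here it is a rate of growth.

\begin{remark}
As in \cite{GN,DK1}, the flow in \eqref{eq:Prandtl} is stationary. It solves the nonlinear Prandtl system with the body force $-U''$. An unforced shear flow evolves by the heat equation, which does not preserve degenerate critical points. There is therefore no conflict with the recent work of Zhu and Wang \cite{ZW} on Sobolev well-posedness of the nonlinear system for data with degenerate critical points.
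\end{remark}

\begin{remark}
Theorem~\ref{thm:upper} holds for all admissible flows, but we do not prove that it is sharp in every case. The main case left open is that of interior critical points of odd order $3\leq n<n_0$, and our $n_0$ is not explicit. For each such $n$, Proposition~\ref{prop:persist} reduces the question to Criterion~\ref{crit} for $V=z^n$ on $\R$. We also give no lower bound for a wall point of order $2$.
\end{remark}

\section{Equivalent forms of the eigenproblem}\label{sec:forms}

\noindent
We use two transformations. The first magnifies a neighbourhood of a critical point. The second replaces the non-local term of $A_k$ by terms that contain only $U''$ and $U'''$. From now on $N=n+2$. Since $A_{-k}$ is the complex conjugate of $A_k$, we take $k\geq1$.

\subsection{Change of scale}

Given $a\geq0$ and $\delta>0$, set
\begin{equation}\label{eq:scale}
z=\frac{y-a}\delta\in J=(z_0,\infty),\qquad z_0=-\frac a\delta,\qquad V(z)=k\delta^2\big(U(a+\delta z)-U(a)\big).
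\end{equation}
Then $\delta^2(A_k+\im kU(a))$ becomes
\[
A_Vu=u''-\im Vu+\im V'\int_{z_0}^zu,\qquad D(A_V)=H^2\cap H^1_0(J).
\]
An eigenvalue $\lambda$ of $A_V$ corresponds to the eigenvalue $\mu=-\im kU(a)+\lambda/\delta^2$ of $A_k$. We call \emph{potential} any smooth real function on $[z_0,\infty)$, with $z_0$ finite, whose first three derivatives decay exponentially.

\begin{lemma}\label{lem:scale}
Let $U$ be admissible, let $a$ have order $n$, and let $\delta=\kappa k^{-1/N}$ with $\kappa>0$ fixed. Then $V\to b\kappa^Nz^n$ locally in $C^3$ as $k\to\infty$. Moreover, the following estimates hold for each $R\geq1$ and all large $k$, with distances measured in $z$.
\begin{enumerate}[(i)]
\item At distance at least $R$ from all critical points, $|V''|+|V'''|\leq C_UR^{-1}|V'|$, where $C_U$ depends only on $U$.
\item Within distance $R$ of a critical point $a'$ of order $n'$, we have $|V''|+|V'''|\leq C\delta^{n'-n}$. If $U(a')\neq U(a)$, we also have $|V''|+|V'''|\leq C\delta^2|V|$. Here $C=C(U,\kappa,R)$.
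\end{enumerate}
\end{lemma}

\begin{proof}
We have $V^{(j)}=k\delta^{2+j}U^{(j)}$ for $j\geq1$, and the convergence follows from Taylor's formula. Let $r(y)$ be the minimum of $1$ and the distance from $y$ to the critical points. By \eqref{eq:order} and \eqref{eq:tail}, $|U''|\leq C|U'|/r$ and $|U'''|\leq C|U'|/r^2$. This gives (i), because there $r\geq R\delta$.

For $|y-a'|\leq R\delta$, Taylor's formula gives $|V''|+|V'''|\leq Ck\delta^{n'+2}=C\kappa^N\delta^{n'-n}$. This is at most $Ck\delta^4$. If $U(a')\neq U(a)$, then $|V|\geq k\delta^2/C$ on the same set, and (ii) follows.
\end{proof}

\subsection{Reduction to the square of a Schr\"odinger operator}

Let $V$ be a potential and $\Re\lambda>0$. Set
\[
P=\lambda+\im V,\qquad L=P-\partial_z^2.
\]
We write $\LD$ and $\LN$ for $L$ with the Dirichlet and the Neumann condition at $z_0$. Their inverses have norm at most $1/\Re\lambda$ on $L^2(J)$, and their Green's functions decay exponentially away from the diagonal (Lemma~\ref{lem:Green}). A non-zero solution of $L\varphi=0$ with either boundary condition grows exponentially, because $(|\varphi|^2)''\geq2\Re\lambda\,|\varphi|^2$. Hence the Green's functions give the only solutions of polynomial growth. Define
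\begin{equation}\label{eq:K}
\Gc=\LN^{-1}\LD^{-1},\qquad Kg=2\im V''\,\Gc g+\im V'''\int_{z_0}^z\Gc g.
\end{equation}

Following \cite{DG,DK1}, we write the stream function as $L\Psi$. The eigenproblem then becomes
\[
L^2\Psi'=2\im V''\Psi'+\im V'''\Psi.
\]
For quadratic $V$ this is the squared harmonic oscillator of \cite{DK1}. The precise statement is as follows.

\begin{prop}\label{prop:square}
\begin{enumerate}[(i)]
\item Let $u\in D(A_V)$ and $f=(\lambda-A_V)u$. Set $\phi=\int_{z_0}^zu$ and $\Psi=\LD^{-1}\phi$. Then $h=2\im V''\Psi'+\im V'''\Psi$ belongs to $L^1\cap L^2$, and
\begin{equation}\label{eq:square}
\Psi'=\Gc(f+h),\qquad h=K(f+h),\qquad u=\LD^{-1}(f+h)+\im V'\Psi.
\end{equation}
\item If $h=Kh$ for some non-zero $h\in L^1(J)$, then $\lambda$ is an eigenvalue of $A_V$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the two identities
\begin{equation}\label{eq:comm}
(L\Psi)'=L\Psi'+\im V'\Psi,\qquad L(V'\Psi)=V'L\Psi-2V''\Psi'-V'''\Psi.
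\end{equation}

(i) The functions $\phi$, $\Psi$ and $\Psi''=P\Psi-\phi$ are $O(z^{1/2})$ at infinity, and hence so is $\Psi'$. Thus $h\in L^1\cap L^2$ and $w:=u-\im V'\Psi\in H^2\cap H^1_0$. By \eqref{eq:comm}, $L\Psi'=w$ and
\[
Lw=Lu-\im V'\phi+h=f+h.
\]
Since $\Psi(z_0)=\phi(z_0)=0$, we have $\Psi''(z_0)=0$. Therefore $\Psi'=\LN^{-1}w$ and $w=\LD^{-1}(f+h)$, which gives \eqref{eq:square}.

(ii) We have $\Gc h\in L^1\cap L^\infty$, so $\Psi=\int_{z_0}^z\Gc h$ is bounded and $h=Kh\in L^2$. The function $\phi=L\Psi$ vanishes at $z_0$. By \eqref{eq:comm}, its derivative is $u=\LD^{-1}h+\im V'\Psi\in D(A_V)$, and $(\lambda-A_V)u=h-Kh=0$. If $u=0$, then $L\Psi=0$, so that $\Psi=0$ and $h=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:model}}\label{sec:model}

\noindent
Let $V=z^n$, and put $\eta=e^{\im\pi/(2N)}z$ and $\lambda_0=Ee^{\im\pi/N}$. Then $P=e^{\im\pi/N}(E+\eta^n)$, and \eqref{eq:ODE} becomes
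\begin{equation}\label{eq:real}
\Ups'''=(E+\eta^n)\Ups'-n\eta^{n-1}\Ups.
\end{equation}
All solutions are entire, and we take $E\geq0$. The proof has three steps:
\begin{enumerate}[(i)]
\item we classify the solutions of \eqref{eq:real} by their growth at infinity;
\item we choose $E>0$ so that a solution with prescribed data at $0$ has polynomial growth;
\item we verify the boundary conditions of Criterion~\ref{crit}.
\end{enumerate}

\smallskip\noindent
\emph{Step (i).} The vector $Y=(\Ups,\eta^{-n/2}\Ups',\eta^{-n}\Ups'')$ solves
\[
Y'=\eta^{n/2}\left[\begin{pmatrix}0&1&0\\0&0&1\\0&1&0\end{pmatrix}+\eta^{-N/2}\begin{pmatrix}0&0&0\\0&-n/2&0\\-n&E\eta^{1-n/2}&-n\end{pmatrix}\right]Y.
\]
The leading matrix has the distinct eigenvalues $0$ and $\pm1$. For such a system, the formal solutions at infinity are the asymptotic expansions of a true fundamental system in any sector of opening less than $2\pi/N$ (\cite[Theorem 12.3]{Wasow}, applied in the variable $\eta^{1/2}$). In the sector $S=\{|\arg\eta|<3\pi/(4N)\}$ we thus have a basis of solutions with
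\[
\Ups_0\sim\eta^n,\qquad \Ups_\pm\sim\eta^{\gamma_\pm}\exp\Big(\pm\tfrac2N\eta^{N/2}\Big),\qquad \Ups_\pm^{(l)}\sim(\pm\eta^{n/2})^l\,\Ups_\pm\quad(l\leq3),
\]
where $\gamma_\pm\in\R$. For any solution $\Ups$, we denote by $c_0(\Ups)$ and $c_\pm(\Ups)$ its coordinates in this basis. If $\Ups$ is real on $\R_+$, then $c_+(\Ups)$ is real.

If $c_+(\Ups)=0$, then $\Ups=c_0\eta^n+o(\eta^n)$ in $S$. By Cauchy's estimates, $\Ups$ then satisfies the condition of Criterion~\ref{crit} as $z\to+\infty$, with $c=c_0e^{-\im\pi/N}$.

\smallskip\noindent
\emph{Step (ii).} For $j\in\{1,2\}$, let $\Ups_{j,E}$ be the solution of \eqref{eq:real} that equals $\eta^j+O(\eta^3)$ at the origin.

\begin{lemma}\label{lem:shoot}
If $j<n$, there exists $E>0$ such that $c_+(\Ups_{j,E})=0$.
\end{lemma}

\begin{proof}
For $\eta>0$, set $u=\Ups'$ and $H=u'-(n-1)u/\eta$. This is the good unknown of \cite{AWXY,MW} for the profile $\eta^n$. Applying $\partial_\eta-(n-1)/\eta$ to \eqref{eq:real}, we get
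\[
u'''-\frac{n-1}\eta u''=(E+\eta^n)H.
\]
Consequently,
\begin{equation}\label{eq:cone}
u'=\frac{n-1}\eta u+H,\qquad H''=\Big(E+\eta^n+\frac{2(n-1)}{\eta^2}\Big)H+\frac{2(n-1)(n-2)}{\eta^3}u.
\end{equation}
All coefficients are non-negative. If $u$, $H$ and $H'$ have the same strict sign at one point, they therefore keep it for larger $\eta$.

Let $\mathcal E_+$ be the set of $E\geq0$ for which these three functions, computed for $\Ups_{j,E}$, are simultaneously positive at some $\eta>0$. Define $\mathcal E_-$ in the same way with negative signs. The two sets are disjoint, and they are open in $[0,\infty)$ by continuous dependence on $E$. By Step (i), $\pm c_+(\Ups_{j,E})>0$ implies $E\in\mathcal E_\pm$. Since $[0,\infty)$ is connected, it suffices to prove that $0\in\mathcal E_-$ and that $\mathcal E_+\neq\emptyset$.

For $E=0$, the solution is a hypergeometric series of type ${}_1F_2$:
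\[
\Ups_{j,0}(\eta)=\sum_{l\geq0}a_l\eta^{j+lN},\qquad a_0=1,\qquad \frac{a_{l+1}}{a_l}=\frac{j+lN-n}{m(m-1)(m-2)},\quad m=j+(l+1)N.
\]
The ratio is negative for $l=0$, because $j<n$, and positive for $l\geq1$. Hence $a_l<0$ for every $l\geq1$, and $\Ups_{j,0}$ tends to $-\infty$ faster than any power. This forces $c_+<0$, so that $0\in\mathcal E_-$.

For large $E$, we use the variable $\xi=\sqrt E\,\eta$, in which \eqref{eq:real} reads
\[
\Ups_{\xi\xi\xi}=\Ups_\xi+E^{-N/2}\big(\xi^n\Ups_\xi-n\xi^{n-1}\Ups\big).
\]
As $E\to\infty$, a positive multiple of $u$ converges locally in $C^2$ to $\cosh\xi$ if $j=1$, and to $\sinh\xi$ if $j=2$. For either limit, $u$, $u_\xi-(n-1)u/\xi$ and the derivative of the latter are positive at a fixed large $\xi$. Thus all large $E$ belong to $\mathcal E_+$.
\end{proof}

\noindent
\emph{Step (iii).} On $[0,\infty)$, with $n\geq3$, we take $j=2$ in Lemma~\ref{lem:shoot}. The function $\Ups_{2,E}$ satisfies Criterion~\ref{crit}.

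On $\R$, with $n$ even, we take $j=1$. Equation \eqref{eq:real} is invariant under $\eta\mapsto-\eta$, and $\Ups_{1,E}$ is odd. The even solutions form a two-dimensional space, so some non-zero even solution $\Ups_{\rm ev}$ has $c_+(\Ups_{\rm ev})=0$.

For every $\Ups$ in the plane spanned by $\Ups_{1,E}$ and $\Ups_{\rm ev}$, the coordinate $c_+$ vanishes both for $\Ups$ and for $\Ups(-\,\cdot)$. We choose $\Ups\neq0$ in this plane with $c_0(\Ups(-\,\cdot))=0$. Then $\Ups(-\,\cdot)$ is a multiple of $\Ups_-$, so $\Ups$ and its derivatives decay as $z\to-\infty$. This proves Theorem~\ref{thm:model}.\qed

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

\subsection{Estimates for the operator $K$}

We say that $P=\lambda+\im V$ belongs to the class $\mathcal P_M$ if $V$ is a potential and
\[
\Re\lambda\geq1/M,\qquad |P''|\leq M(|P|+|P'|).
\]
We introduce
\[
\Omega=|P|+|P'|^{2/3},\qquad \|g\|_X=\int_J\frac{|g|}{\Omega^2},\qquad q=\frac{|P''|}{|P|^{3/2}}+\frac{|P'''|}{|P|^2},\qquad \Ic(P)=\int_Jq.
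\]
For a fixed $P$, the norm of $X$ is equivalent to that of $L^1(J)$. By Lemma~\ref{lem:Green}, the kernel of $\Gc$ satisfies
\[
|\Gc(z,z')|\leq C\,\Omega(z)^{1/2}\Omega(z')^{-2},\qquad \int_J|\Gc(z,z')|\,dz\leq C\,\Omega(z')^{-2}.
\]
Hence, with constants that depend only on $M$,
\begin{equation}\label{eq:Gbound}
|\Gc g|\leq C\,\Omega^{1/2}\|g\|_X,\qquad \|\Gc g\|_{L^1}\leq C\|g\|_X.
\end{equation}
For the kernel of the operator $K$ in \eqref{eq:K} we obtain
\begin{equation}\label{eq:Kbound}
\Omega(z)^{-2}\,|K(z,z')|\,\Omega(z')^2\leq Cq(z),\qquad \|K\|_{X\to X}\leq C\,\Ic(P).
\end{equation}

We call a potential \emph{$M$-regular}, where $M\geq1$, if $J$ is the union of at most $M$ intervals on which $V$ is monotone, and if
\begin{equation}\label{eq:regular}
|V''|+|V'''|\leq M|V'|+\rho\,(1+|V|)
\end{equation}
for some function $\rho\geq0$ with $\|\rho\|_{L^1}+\|\rho\|_{L^\infty}\leq M$.

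\begin{lemma}\label{lem:I}
If $V$ is $M$-regular and $\sigma\geq1$ is real, then $P=\sigma+\im V$ belongs to $\mathcal P_{2M}$, and $\Ic(P)\leq C(M)\,\sigma^{-1/2}$.
\end{lemma}

\begin{proof}
We have $1+|V|\leq2|P|$, which gives the first claim. Since $|P|\geq\sigma\geq1$, we also have
\[
q\leq M|V'||P|^{-3/2}+2\rho\,\sigma^{-1/2}.
\]
On each interval of monotonicity, the integral of $|V'||P|^{-3/2}$ is at most $\int_\R(\sigma^2+v^2)^{-3/4}dv=C\sigma^{-1/2}$.
\end{proof}

\subsection{The resolvent and the semigroup}

For bounded $k$, Theorem~\ref{thm:upper} follows from $\|e^{tA_k}\|\leq e^{C_0|k|t}$, so we assume that $k$ is large. Let $a$ be a critical point of least order $n$, and let $\delta=k^{-1/N}$ in \eqref{eq:scale}. Lemma~\ref{lem:scale} with $R=1$ gives
\[
|V''|+|V'''|\leq C|V'|+C\,\mathbf 1_Z,
\]
where $Z$ is the union of the intervals of radius $1$ around the critical points. Hence $V+\Im\lambda$ is $M$-regular, with $M$ independent of $k$ and $\lambda$. By Lemma~\ref{lem:I} and \eqref{eq:Kbound}, there is $\sigma_0\geq1$, independent of $k$, such that
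\[
\|K\|_{X\to X}\leq\tfrac12\qquad\text{whenever }\Re\lambda\geq\sigma_0.
\]

Fix such a $\lambda$, and let $u,f,\Psi,h$ be as in Proposition~\ref{prop:square}(i). In the rest of the argument we keep only crude powers of $k$. By \eqref{eq:tail},
\[
\sum_{j=1}^3\big\|(1+z-z_0)^{1/2}V^{(j)}\big\|_{L^1\cap L^\infty}\leq Ck,\qquad 1\leq\Omega\leq C(|\lambda|+k).
\]
Since $\|\Gc f\|_{L^2}\leq\|f\|_{L^2}$, the Cauchy--Schwarz inequality gives $\|Kf\|_{L^1\cap L^2}\leq Ck\|f\|_{L^2}$. The identity $h=Kf+Kh$ then yields
\[
\|h\|_X\leq2\|Kf\|_X\leq Ck\|f\|_{L^2}.
\]
Using \eqref{eq:Gbound}, we deduce
\[
|\Psi(z)|\leq C\big((z-z_0)^{1/2}+k\big)\|f\|_{L^2},\qquad \|h\|_{L^2}\leq Ck^2(|\lambda|+k)^{1/2}\|f\|_{L^2}.
\]
By the last formula in \eqref{eq:square},
\[
\|u\|_{L^2}\leq Ck^2(|\lambda|+k)^{1/2}\|(\lambda-A_V)u\|_{L^2}.
\]
The half-plane $\Re\lambda\geq\sigma_0$ is connected and meets the resolvent set, and the norm of the resolvent blows up at the boundary of the spectrum. The whole half-plane therefore lies in the resolvent set. In the original variables,
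\begin{equation}\label{eq:resolvent}
\|(\mu-A_k)^{-1}\|\leq Ck^2(|\mu|+k)^{1/2}\qquad\text{for }\Re\mu\geq\sigma_k:=\sigma_0k^{2/N}.
\end{equation}

A Neumann series around $\partial_y^2$ also shows that $\|(\mu-A_k)^{-1}\|\leq(C_0k)^{-1}$ for $|\Im\mu|\geq2C_0k$. We may thus write
\[
e^{tA_k}=\frac1{2\pi\im}\int_\Gamma e^{\mu t}(\mu-A_k)^{-1}d\mu,
\]
where $\Gamma$ is the boundary of the half-strip $\{\Re\mu\leq\sigma_k,\ |\Im\mu|\leq2C_0k\}$. By \eqref{eq:resolvent}, the vertical side contributes at most $Ck^{7/2}e^{\sigma_kt}$. The horizontal sides contribute at most $C(kt)^{-1}e^{\sigma_kt}$. This proves the theorem for $t\geq1/k$. For $t\leq1/k$ we have $\|e^{tA_k}\|\leq e^{C_0}$.\qed

\section{Proof of Theorem~\ref{thm:eigen}: from local modes to eigenvalues}\label{sec:eigen}

\subsection{Persistence of a local mode}

We use Fredholm's theory \cite{Fr} in the following form. Let $T$ be an integral operator on $L^1(J)$ with a continuous kernel such that $|T(z,z')|\leq p(z)$, where $p\in L^1(J)$. A change of variables reduces this to the classical case of a bounded kernel on a bounded interval. The determinant
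\[
d=1+\sum_{m\geq1}\frac{(-1)^m}{m!}\int_{J^m}\det\big[T(z_i,z_l)\big]_{i,l=1}^m\,dz_1\cdots dz_m
\]
and the first minor are estimated by Hadamard's inequality. This gives
\begin{equation}\label{eq:Fredholm}
|d-1|\leq\sum_{m\geq1}\frac{m^{m/2}}{m!}\|p\|_{L^1}^m,\qquad |d|\,\|g\|_{L^1}\leq C\|(1-T)g\|_{L^1},
\end{equation}
where $C$ depends only on an upper bound for $\|p\|_{L^1}$. If $d=0$, then $1-T$ has a non-trivial kernel.

\begin{prop}\label{prop:persist}
Let $V_j$ be $M$-regular potentials on $(z_j,\infty)$, with $M$ fixed. Assume that either $z_j\to-\infty$ or $z_j=0$ for all $j$, and that $V_j\to V$ locally in $C^3$, on $\R$ or on $[0,\infty)$ respectively. Assume also that
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\ \limsup_{j\to\infty}\int_R^\infty\frac{|V_j'''|}{1+V_j^2}\,dz=0.
\end{equation}
If $V$ satisfies Criterion~\ref{crit} with the value $\lambda_0$, then for large $j$ the operator $A_{V_j}$ has an eigenvalue $\lambda_j$, and $\lambda_j\to\lambda_0$.
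\end{prop}

\begin{proof}
\emph{Part (i): the determinants.} Let $K_j(\lambda)$ be the operator \eqref{eq:K} associated with $\lambda+\im V_j$. By \eqref{eq:Kbound}, Fredholm's theory applies to $T=\Omega^{-2}K_j\Omega^2$. We call its determinant $d_j(\lambda)$. The conjugation by $\Omega^2$ does not change the determinants in the series, so $d_j$ is holomorphic in $\{\Re\lambda>0\}$.

For $\lambda$ in a compact subset of this half-plane, $|\lambda+\im V_j|$ and $|1+\im V_j|$ are comparable. By Lemma~\ref{lem:I} and \eqref{eq:Fredholm}, the functions $d_j$ are therefore locally uniformly bounded. The same two estimates provide a large real $\sigma$ such that $|d_j(\sigma)-1|\leq1/2$ for all $j$.

\smallskip\noindent
\emph{Part (ii): $d_j(\lambda_0)\to0$.} Set $P_j=\lambda_0+\im V_j$ and $\mathcal L_j\phi=P_j\phi'-P_j'\phi-\phi'''$. Note that $\mathcal L_jP_j=-\im V_j'''$. Let $\Ups$ and $c$ be as in Criterion~\ref{crit}.

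For $R\geq1$, let $\chi$ be a cut-off that equals $1$ on $[-R,R]$ and vanishes outside $[-R-1,R+1]$, with derivatives bounded independently of $R$. Put
\[
\theta=(1-\chi)\mathbf 1_{z>0},\qquad \phi_j=\chi\Ups+c\,\theta P_j.
\]
For large $j$ we have $\phi_j(z_j)=0$ and $u_j=\phi_j'\in D(A_{V_j})$. Moreover,
\[
f_j:=(\lambda_0-A_{V_j})u_j=\mathcal L_j\phi_j=\chi\mathcal L_j\Ups+[\mathcal L_j,\chi]\big(\Ups-c\,\mathbf 1_{z>0}P_j\big)-\im c\,\theta V_j'''.
\]
The first term has fixed compact support and tends uniformly to $0$ as $j\to\infty$. The second is supported in $R\leq|z|\leq R+1$, and the commutator satisfies
\[
|[\mathcal L_j,\chi]w|\leq C|P_j|\,(|w|+|w'|+|w''|).
\]
Since $\|f_j\|_X\leq\int|f_j||P_j|^{-2}$, the boundary conditions of Criterion~\ref{crit} and \eqref{eq:tight} give
\begin{equation}\label{eq:small}
\lim_{R\to\infty}\ \limsup_{j\to\infty}\|f_j\|_X=0.
\end{equation}

Let $\Psi_j$ and $h_j$ be given by Proposition~\ref{prop:square}(i), and set $g_j=f_j+h_j$. Then $(1-K_j(\lambda_0))g_j=f_j$ and $\Psi_j'=\Gc g_j$. By \eqref{eq:Gbound} and \eqref{eq:Fredholm},
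\[
|d_j(\lambda_0)|\,\|\Psi_j\|_{L^\infty}\leq C|d_j(\lambda_0)|\,\|g_j\|_X\leq C\|f_j\|_X,
\]
with $C$ independent of $j$ and $R$.

Fix a test function $\zeta$, supported in the interior of the domain of $V$, with $\int\Ups\zeta=1$. For large $R$ and $j$,
\[
1=\int\phi_j\zeta=\int\Psi_j\,(P_j\zeta-\zeta'')\leq C\|\Psi_j\|_{L^\infty}.
\]
Together with \eqref{eq:small}, the last two displays prove that $d_j(\lambda_0)\to0$.

\smallskip\noindent
\emph{Part (iii): conclusion.} By Montel's theorem, every subsequence of $(d_j)$ has a further subsequence that converges locally uniformly. The limit vanishes at $\lambda_0$ but not at $\sigma$. By Hurwitz's theorem, $d_j$ has a zero $\lambda_j$ for large $j$, with $\lambda_j\to\lambda_0$. By Proposition~\ref{prop:square}(ii), these zeros are eigenvalues.
\end{proof}

\subsection{Extrema and critical points at the wall}

We prove Theorem~\ref{thm:eigen}(i). Replacing $U$ by $-U$ conjugates $A_k$, so we may assume $b>0$. Take $\delta=(bk)^{-1/N}$, and denote by $V_k$ the potential \eqref{eq:scale}. Then $V_k\to z^n$. The left endpoint tends to $-\infty$ if $a>0$, and equals $0$ if $a=0$.

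Every critical point has order at least $n$ or lies at a different level from $a$. Lemma~\ref{lem:scale} with $R=1$ therefore shows that $V_k$ is $M$-regular, with $M$ independent of $k$.

To verify \eqref{eq:tight}, fix $R$. The points at distance at least $R$ from all critical points contribute at most $\pi MC_U/R$ to the integral. For large $k$, any other point $z\geq R$ lies within distance $R$ of a critical point $a'>a$. By assumption, $a'$ has order larger than $n$ or lies at a different level. In both cases Lemma~\ref{lem:scale}(ii) gives $|V_k'''|\leq C\delta(1+|V_k|)$, so these points contribute $O(\delta)$.

Theorem~\ref{thm:model} and Proposition~\ref{prop:persist} now give eigenvalues $\lambda_k\to Ee^{\im\pi/N}$ of $A_{V_k}$. This is the claim.

\subsection{Monotone flows}

We prove Theorem~\ref{thm:eigen}(ii). Here $n$ is odd, and we may again assume $b>0$. The point is that the exponential profile satisfies Criterion~\ref{crit} on $\R$ explicitly:
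\begin{equation}\label{eq:exp}
V(z)=e^z,\qquad \lambda_0=1,\qquad \Ups(z)=e^z,\qquad c=-\im.
\end{equation}

Take $\delta=(n^nbk)^{-1/N}$, so that $V\to V_*:=(z/n)^n$ as $k\to\infty$. Distinguishing $|z|\geq n/2$ from $|z|<n/2$, we find
\[
|V_*''|+|V_*'''|\leq6|V_*'|+2^{4-n}\mathbf 1_{|z|\leq n/2}.
\]
We apply Lemma~\ref{lem:scale} with $R=\max(1,C_U)$, and we use the convergence to $V_*$ on $|z|\leq R$. All other critical points lie at different levels, because $U$ is strictly monotone. Hence, for all large $k$,
\begin{equation}\label{eq:odd}
|V''|+|V'''|\leq6|V'|+\rho\,(1+|V|),\qquad \|\rho\|_{L^1}+\|\rho\|_{L^\infty}\leq(n+2)2^{4-n}.
\end{equation}
In particular, $V$ is $6$-regular when $n\geq5$, whatever the flow $U$.

It suffices to show that, for $n\geq n_0$ and large $k$, the operator $A_V$ has an eigenvalue in the disc $|\lambda-1|<1/2$. Suppose that this fails for flows $U_j$ with critical points of orders $n_j\to\infty$. For each $j$, choose a frequency for which there is no such eigenvalue. We take it so large that \eqref{eq:odd} holds, that $z_0\leq-j$, and that $\|V-V_*\|_{C^3(|z|\leq2n_j)}\leq1/j$.

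The translates $V_j(z)=V(n_j+z)$ converge to $e^z$ locally in $C^3$. They are increasing, so \eqref{eq:odd} gives
\[
\limsup_{j\to\infty}\int_R^\infty\frac{|V_j'''|}{1+V_j^2}\,dz\leq6\int_{e^R}^\infty\frac{dv}{1+v^2}\leq6e^{-R}.
\]
By \eqref{eq:exp} and Proposition~\ref{prop:persist}, the operators $A_{V_j}$ have eigenvalues that tend to $1$. This is a contradiction.\qed

\section{Proof of Corollary~\ref{cor:Gevrey} and some examples}\label{sec:cor}

\noindent
Since $2/(n+2)=1/s_*$, part (i) follows by applying Theorem~\ref{thm:upper} to each Fourier mode.

For part (ii), let $a$ be the largest critical point of order $n$. In each of the three cases, Theorem~\ref{thm:eigen} applies at $a$. For $k\geq k_0$, it gives eigenfunctions $w_k$ with $\|w_k\|_{L^2}=1$ and eigenvalues with $\Re\mu_k\geq c\,k^{1/s_*}$, where $c>0$. As in \cite{GN}, we superpose the unstable modes. Choose $\gamma$ with $1/s<\gamma<1/s_*$ and set
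\[
u^{\rm in}(x,y)=\sum_{k\geq k_0}e^{-k^\gamma}\,2\Re\big(e^{\im kx}w_k(y)\big).
\]
This datum belongs to $G^s_\tau$ for every $\tau$. A solution would satisfy
\[
\|u_k(t)\|_{L^2}\geq\exp\big(c\,t\,k^{1/s_*}-k^\gamma\big).
\]
For every $t>0$ the right-hand side is unbounded in $k$, so no solution exists.

For part (iii), all critical points at the extremal level are interior and of even order. Among them we select those of least order, say $n'$, and we let $a$ be the largest. Theorem~\ref{thm:eigen}(i) applies at $a$, and the same construction works for $s>1+n'/2$.\qed

\smallskip
If all derivatives of $U$ decay exponentially, the eigenvalue equation gives $\|w_k\|_{H^m}\leq C_mk^m$. The data constructed above then belong to $H^m(\mathbb T\times\R_+)$ for every $m$.

The table lists some admissible flows, normalised by $U(0)=0$, for which Corollary~\ref{cor:Gevrey} gives the exact threshold. The flows in the last two rows are strictly increasing.

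\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|c|}
\hline
$U'(y)$ & critical point & Gevrey threshold\\
\hline
$(1-y)^3e^{-y}$ & maximum of order $4$ & $3$\\
$(1-y)^{2m-1}e^{-y}$, $m\geq1$ & maximum of order $2m$ & $m+1$\\
$y^2e^{-y}$ & wall point of order $3$ & $5/2$\\
$(1-y)^{2m}e^{-y}$, $2m+1\geq n_0$ & inflection point of order $2m+1$ & $m+3/2$\\
\hline
\end{tabular}
\end{center}

\appendix

\section{Green's functions for an imaginary potential}\label{sec:app}

\noindent
The weight $\Omega=|P|+|P'|^{2/3}$ reflects the usual Airy scaling for Schr\"odinger operators with imaginary potentials (see for instance \cite{GGN}). We need the following pointwise bounds, in which
\[
\ell(z,z')=\Big|\int_z^{z'}\Omega^{1/2}\Big|.
\]

\begin{lemma}\label{lem:Green}
Let $P\in\mathcal P_M$, and let $G$ be the Green's function of $\LD$ or of $\LN$. There are $c,C>0$, depending only on $M$, such that
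\[
|G(z,z')|\leq C\,\Omega(z)^{-1/2}e^{-c\ell(z,z')},\qquad |\Gc(z,z')|\leq C\,\Omega(z)^{1/2}\Omega(z')^{-2}e^{-c\ell(z,z')}.
\]
In particular, $\int_J|\Gc(z,z')|\,dz\leq C\,\Omega(z')^{-2}$.
\end{lemma}

\begin{proof}
\emph{Part (i): the weight varies slowly.} We claim that, for every $\varepsilon>0$,
\begin{equation}\label{eq:slow}
\Omega(z)\leq C(M,\varepsilon)\,\Omega(z')\,e^{\varepsilon\ell(z,z')}.
\end{equation}
Let $F=|P|^3+\alpha|P'|^2+\beta$, with $\alpha,\beta\geq1$. Then $F\geq\Omega^3/4+\beta$. Since $\Omega\geq1/M$, we also have $F\leq C(M,\alpha,\beta)\,\Omega^3$, and
\[
|F'|\leq3|P|^2|P'|+2\alpha M|P'|(|P|+|P'|)\leq\tfrac32\alpha^{-1/2}\Omega^{1/2}F+C(M)\,\alpha\,\Omega^3.
\]
We first choose $\alpha$ so that the first term is at most $\varepsilon\Omega^{1/2}F$. The second term obeys the same bound wherever $\Omega^{1/2}\geq4C(M)\alpha/\varepsilon$. It does so at the remaining points if $\beta$ is large. Thus $|(\log F)'|\leq2\varepsilon\Omega^{1/2}$, and \eqref{eq:slow} follows.

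\smallskip\noindent
\emph{Part (ii): the decaying solution.} By the Lax--Milgram theorem, there is a non-zero $\varphi_+\in H^1(J)$ with $L\varphi_+=0$. It satisfies
\begin{equation}\label{eq:Weyl}
-\Re(\varphi_+'\overline{\varphi_+})(z)=\int_z^\infty\big(|\varphi_+'|^2+\Re\lambda\,|\varphi_+|^2\big)>0.
\end{equation}
Hence $\varphi_+$ has no zeros. We set $m_+=-\varphi_+'/\varphi_+$ and claim that $\Re m_+\geq c(M)\,\Omega^{1/2}$.

If not, there are $P_j\in\mathcal P_M$ and points $s_j$ such that $r_j\Re m_+(s_j)\to0$, where $r_j=\Omega(s_j)^{-1/2}\leq M^{1/2}$. For $\xi\in[0,1]$, put
\[
Q_j(\xi)=r_j^2P_j(s_j+r_j\xi),\qquad \varphi_j(\xi)=\frac{\varphi_+(s_j+r_j\xi)}{\varphi_+(s_j)}.
\]
Then
\[
|Q_j(0)|+|Q_j'(0)|^{2/3}=1,\qquad |Q_j''|\leq C(M)(|Q_j|+|Q_j'|).
\]
By Gronwall's lemma and the Arzel\`a--Ascoli theorem, a subsequence of $(Q_j)$ converges in $C^1$ to some $Q\not\equiv0$. By \eqref{eq:Weyl}, $\int_0^1|\varphi_j'|^2\to0$, so $\varphi_j\to1$ uniformly. Passing to the limit in $\varphi_j''=Q_j\varphi_j$ in the sense of distributions gives $Q=0$, a contradiction.

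\smallskip\noindent
\emph{Part (iii): the kernels.} Let $\varphi_-\neq0$ solve $L\varphi_-=0$ with the boundary condition at $z_0$. Integrating from $z_0$ as in \eqref{eq:Weyl}, we see that $m_-=\varphi_-'/\varphi_-$ has positive real part in $J$. For $z\leq z'$,
\[
G(z,z')=G(z',z)=\frac1{m_+(z)+m_-(z)}\exp\Big(-\int_z^{z'}m_+\Big).
\]
Part (ii) and \eqref{eq:slow} give the bound on $G$, after decreasing $c$. It follows that
\[
|\Gc(z,z')|\leq C\int_J\Omega(s)^{-1}e^{-c\ell(z,s)-c\ell(s,z')}\,ds.
\]
By \eqref{eq:slow},
\[
\Omega(s)^{-3/2}\leq C\,\Omega(z)^{1/2}\Omega(z')^{-2}e^{\frac c3(\ell(z,s)+\ell(s,z'))}.
\]
The bound on $\Gc$, with $c/3$ in place of $c$, now follows from the triangle inequality for $\ell$ and from
\[
\int_J\Omega(s)^{1/2}e^{-\frac c3\ell(z,s)}\,ds\leq\frac6c.
\]
The same integral gives the last assertion of the lemma.
\end{proof}

\end{document}
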